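\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand\RR{\mathbb R}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\cA{\mathcal A}
\newcommand\cK{\mathcal K}
\newcommand\cT{\mathcal T}
\newcommand\cW{\mathcal W}
\newcommand\fm{\mathfrak m}
\newcommand\uR{\underline R}
\newcommand\vt{\vartheta}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Sobolev threshold for soft potential]
{Boltzmann equation without angular cutoff in the whole space:
the Sobolev threshold for soft potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q20, 35A01, 35R25, 35H10, 76P05}
\keywords{Boltzmann equation, non-cutoff cross sections, soft potential,
global existence, unbounded data, norm inflation}

\begin{abstract}
We study the non-cutoff Boltzmann equation near a Maxwellian in $\RR^3$ for
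all soft potentials $-3<\gamma\le-2s$, $0<s<1$. For data in
$H^r_xL^2_v\cap L^2_xH^{\alpha r}_v$, $0<\alpha<1+2s$, with enough velocity
moments, we find the explicit exponent $r_c(\alpha)$ above which small data have
unique global solutions, and below which there is norm inflation. If
$\gamma+2s>-3/2$ and $\alpha>2s$, then $r_c<3/2$, so the initial density may be
unbounded. For inverse power laws, every $r>(1+3s)/(1+2s)$ is reached.
When $r\le3/2$ we assume that the initial distribution dominates a multiple of
the Maxwellian. We show that non-negativity alone is not enough if $r<3/2$ and
$s\ge1/2$. The exponent $3/2$ and the restriction $\gamma+2s>-3/2$ of the known
theory in $H^r_xL^2_v$ are also shown to be optimal up to the endpoints.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper continues the study of the Cauchy problem for soft potentials made by
Alexandre, Morimoto, Ukai, Xu and Yang in \cite{AMUXY}. Its aim is to determine
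how much Sobolev regularity their global existence theorems really need.

Consider
\begin{equation}\label{eqF}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0,\qquad x,v\in\RR^3,
\end{equation}
where
\begin{gather*}
Q(f,g)=\int_{\RR^3}\int_{\mathbb S^2}B\,(f'_*g'-f_*g)\,d\sigma dv_*,\\
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad
v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\end{gather*}
Let $\theta$ be the angle between $v-v_*$ and $\sigma$. Throughout the paper,
$B$ is supported in $0<\theta\le\pi/2$, where it satisfies
\begin{equation}\label{hyp}
B=|v-v_*|^\gamma b(\cos\theta),\quad b(\cos\theta)\sim\theta^{-2-2s},\quad
0<s<1,\quad -3<\gamma\le-2s .
\end{equation}
Put $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, $M=\sqrt\mu$ and
$\Gamma(f,g)=M^{-1}Q(Mf,Mg)$. For $F=\mu+Mg$, the problem \eqref{eqF} becomes
\begin{equation}\label{eqg}
\partial_tg+v\cdot\nabla_xg=\Gamma(M+g,g)+\Gamma(g,M),\qquad g|_{t=0}=g_0 .
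\end{equation}
Under the further restriction $\gamma+2s>-3/2$, Theorems 1.4 and 1.5 of
\cite{AMUXY} give global solutions for data which are small in $H^3_xL^2_v$, or
in a weighted space $H^6_{x,v}$.

We shall work in the spaces $X^{r,m}_\ell$ with norm
\[
\|g\|_{X^{r,m}_\ell}=\|g\|_{H^r_xL^2_v}+\|g\|_{L^2_xH^m_v}
+\|\la v\ra^\ell g\|_{L^2_{x,v}} .
\]
Set
\[
\eta=-(\gamma+2s)\in[0,3-2s),\qquad
\kappa=\min\Big\{\frac32-\eta,\ \frac12\Big\},
\]
and define, for $0<\alpha<1+2s$,
\[
r_c(\alpha)=
\begin{cases}
\dfrac32-\kappa\Big(1-\dfrac{2s}\alpha\Big)^{+}&\text{if }\kappa>0,\\[3mm]
\dfrac32+\dfrac{|\kappa|}\alpha&\text{if }\kappa\le0 .
\end{cases}
\]
Solutions are understood in the sense of distributions. The energy space
$Y^{m,\ell}_T\subset L^\infty([0,T];X^{r,m}_\ell)$ is defined in \eqref{defY}.
The first result is local in time and allows large data.

\begin{theo}\label{th-local}
Let $0<\alpha<1+2s$, $r>r_c(\alpha)$, $m=\alpha r$ and $0<\delta\le1$. There is
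$\ell_0$ such that the following holds for $\ell\ge\ell_0$. Let
$g_0\in X^{r,m}_\ell$, and assume one of the conditions
\begin{itemize}
\item[(i)] $F_0\ge\delta\mu$;
\item[(ii)] $F_0\ge0$, $r>3/2$, and $\|g_0\|_{X^{r,m}_\ell}$ is small enough.
\end{itemize}
Then \eqref{eqg} has a unique solution $g\in Y^{m,\ell}_T$, where $T>0$ depends on
the data only through $\delta$ and an upper bound for $\|g_0\|_{X^{r,m}_\ell}$.
It satisfies $F\ge0$ and $\|g\|_{Y^{m,\ell}_T}\le C_\delta\|g_0\|_{X^{r,m}_\ell}$.
\end{theo}

The solution depends on the data in a Lipschitz way in a weaker norm, see
\eqref{lip}. For small data it is global.

\begin{theo}\label{th-global}
Let $\alpha,r,m,\delta,\ell_0$ be as above. There are $\ell$ and $\varepsilon>0$
with the following property. Assume $\|g_0\|_{X^{r,m}_\ell}\le\varepsilon$ and
$F_0\ge0$, and if $r\le3/2$ assume also $F_0\ge\delta\mu$. Then \eqref{eqg} has a
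global solution with $F\ge0$ and
\[
\sup_{t\ge0}\|g(t)\|_{X^{r,m}_{\ell_0}}\le C_\delta\|g_0\|_{X^{r,m}_\ell}.
\]
It is the only solution which belongs to $Y^{m,\ell_0}_T$ for every $T$.
\end{theo}

The next theorem shows that $r_c(\alpha)$ cannot be lowered. By a
\emph{classical solution} on $[0,T]$ we mean a solution
$g\in L^\infty([0,T];H^6(\RR^6))$ with $F\ge0$.

\begin{theo}\label{th-ill}
Let $0<\alpha<1+2s$, $0<r<r_c(\alpha)$ and $\ell\ge0$. For every $\varepsilon>0$
there are $T\in(0,\varepsilon)$ and $0\le g_0\in C_c^\infty(\RR^6)$ with
$\|g_0\|_{X^{r,\alpha r}_\ell}\le\varepsilon$, such that no classical solution of
\eqref{eqg} on $[0,T]$ satisfies $\|g(T)\|_{H^r_xL^2_v}\le1/\varepsilon$.
\end{theo}

Thus the classical solution either breaks down or becomes arbitrarily large,
although $F_0\ge\mu$. By taking $\alpha$ small, we get norm inflation in the scale
$H^r_xL^2_v$ of \cite[Theorem 1.4]{AMUXY} for $0<r<3/2$, and for every $r>0$ if
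$\gamma+2s<-3/2$. Finally, the lower bound on $F_0$ cannot simply be dropped.

\begin{theo}\label{th-vac}
Let $1<\alpha<1+2s$, $r_c(\alpha)<r<3/2$ and $\ell\ge0$. For every $\varepsilon>0$
there are $T\in(0,\varepsilon)$ and $g_0\in\mathcal S(\RR^6)$ with $F_0\ge0$ and
$\|g_0\|_{X^{r,\alpha r}_\ell}\le\varepsilon$, such that no classical solution on
$[0,T]$ satisfies $\|g(T)\|_{L^2_xH^{\alpha r}_v}\le1/\varepsilon$.
\end{theo}

Since $r_c<3/2$ forces $\alpha>2s$, the condition $\alpha>1$ is automatic if
$s\ge1/2$. This covers all inverse power laws $\gamma=1-4s$ satisfying \eqref{hyp}.

As $\alpha\uparrow1+2s$, the threshold $r_c(\alpha)$ tends to
\[
\frac{1+3s}{1+2s}\quad\text{if }\gamma+2s\ge-1,\qquad\qquad
\frac{s-\gamma}{1+2s}\quad\text{if }\gamma+2s\le-1 .
\]
The first case contains the inverse power laws. The second value is the critical
exponent for the scaling
$\lambda^{3+\gamma+2s}F(\lambda^{2s}t,\lambda^{1+2s}x,\lambda v)$. For example,
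Theorem \ref{th-global} applies to $F_0=(1+\varepsilon|x|^{-p}e^{-|x|^2})\mu$
whenever $0<p<\kappa/(1+2s)$.

Some questions remain open. We do not treat $r=r_c(\alpha)$ or $\alpha\ge1+2s$. We
do not know whether the lower bound on $F_0$ is needed when $\alpha\le1$ or $r=3/2$.
The number $\ell$ is not optimized, and our existence theorems do not contain the
results without weight, or those with polynomial tails, recalled below.

We now describe earlier work. Global solutions near equilibrium were constructed in
\cite{AMUXY} and, on the torus, by Gressman and Strain \cite{GS}. Strain \cite{Str}
covered all $\gamma>-3$ in the whole space, for data with four derivatives. For
$\gamma+2s>-3/2$, the regularity in $x$ was lowered to $B^{3/2}_{2,1}$ by Morimoto
and Sakamoto \cite{MS}, and to the Wiener algebra by Duan, Liu, Sakamoto and Strain
\cite{DLSS} and by Duan, Sakamoto and Ueda \cite{DSU}. Bounded data were treated in
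\cite{AMSY,SS,HST}. Chen, Nguyen and Yang \cite{CNY} proved well-posedness for all
soft potentials in a scaling-critical norm of $L^\infty$ type in $x$. In all these
works the data are bounded in $x$. To our knowledge, the only existence theory
beyond this class is that of the renormalized solutions with defect measure of
\cite{AV}. Deng and Sakamoto \cite{DS} recently proved a uniqueness theorem in which
one of the two solutions may be unbounded. Under angular cutoff the situation is
different: the threshold in $H^r_xL^2_v$ is $r=1$, as shown by Chen and Holmer
\cite{CH} for the constant kernel, and by Chen, Shen and Zhang \cite{CSZ} for hard
spheres near equilibrium.

Let us explain the method. For unbounded data, $\Gamma(g,\cdot)$ is not a small
perturbation of the linearized operator. We keep $\Gamma(M+g,\cdot)$ together and
use its sign, so that only commutators have to be estimated. These are controlled by
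two gains: $\Gamma(f,\cdot)$ needs only $f\in H^{-\kappa}_v$, up to an arbitrarily
small loss, and low velocity frequencies gain half a derivative in $x$ in $L^2_t$. We
get the second gain from a multiplier built into the energy, as in the commutator
method of \cite{JLT}. A lower bound on $F$, negative velocity regularity and a
multiplier of this kind are also combined in \cite{DS}. Once the solution has become
smooth, it is continued by the theorem of \cite{Str}.

For Theorem \ref{th-ill}, a family of beams focusing at one place makes the diffusion
coefficient oscillate in $x$, and the oscillation is passed on to a packet of high
velocity frequency. The focusing geometry comes from \cite{CH}. The solution is
controlled by a high order approximation, in the manner of Grenier \cite{Gre}, and by
an $L^1$ stability estimate of the type used by Desvillettes and Mouhot \cite{DM}.

Section \ref{s2} deals with the collision operator in the variable $v$, and Section
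\ref{s3} with the estimates in $(t,x,v)$. Theorems \ref{th-local} and \ref{th-global}
are proved in Sections \ref{s4} and \ref{s5}. Theorems \ref{th-ill} and \ref{th-vac}
are proved in Section \ref{s6}.

\smallskip
\noindent{\bf Notations:} We write $z=v-v_*$ and $y=v'-v=v_*-v'_*$. The Fourier
variables of $(x,v)$ are $p=(k,\xi)$, and $\xi^-=(\xi-|\xi|\sigma)/2$. Norms and
scalar products without index are those of $L^2$. We fix a smooth radial function
$0\le\chi\le1$, supported in the unit ball and equal to $1$ on the ball of radius
$1/2$. The signs $\lesssim$ and $\sim$ denote one-sided and two-sided inequalities
up to constants.

\section{Estimates of the collision operator in velocity space}\label{s2}

We shall use the identities $|y|=|z|\sin\frac\theta2$ and
$|v'-v_*|=|v-v'_*|=|z|\cos\frac\theta2$, and the weak form
\begin{equation}\label{weak}
(\Gamma(f,g),h)=\iiint B\,f_*g\,(M'_*h'-M_*h).
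\end{equation}
For $h\in C_c^\infty$, this is bounded by
$C\iint(1+|z|^\gamma)|f_*g|\lesssim\|\la v\ra^2f\|\|\la v\ra^2g\|$, which gives a
meaning to \eqref{eqg}. The cancellation lemma \cite[Lemma 1]{ADVW} states that
\begin{equation}\label{canc}
\iiint B\,f_*(g'-g)=C_b\iint|z|^\gamma f_*g,\qquad 0<C_b<\infty .
\end{equation}
The Carleman representation, see \cite[Sections 4 and 5]{Sil}, reads
\begin{equation}\label{carl}
Q(f,g)=\mathrm{p.v.}\int K_f(v,y)\big(g(v+y)-g(v)\big)dy+C_b\,(f*|z|^\gamma)\,g .
\end{equation}
Here $K_f$ is linear in $f$ and even in $y$. For $f\ge0$ and $\rho>0$, it is
non-negative and
\begin{equation}\label{carl2}
\int K_f(v,y)\min\{|y|^2,\rho^2\}\,dy\lesssim\rho^{2-2s}(f*|z|^{-\eta})(v).
\end{equation}

\subsection{Coercivity for a non-negative coefficient}

\begin{lemm}\label{l-sign}
Let $G\ge0$, $\ell\ge0$, $u=\la v\ra^\ell g$ and
$D_G(u)=\iiint BG_*M_*(u'-u)^2$. Then
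\[
(\Gamma(G,g),\la v\ra^{2\ell}g)\le-\frac14D_G(u)
+C_\ell\iint\la v_*\ra^2G_*(1+|z|^\gamma)u^2 .
\]
\end{lemm}

\begin{proof}
Let $\Theta=M(v_*-y)\la v+y\ra^\ell\la v\ra^{-\ell}$. By \eqref{weak}, the left side
equals
\[
\iiint BG_*M_*u(u'-u)+\iiint BG_*(\Theta-M_*)uu' .
\]
By \eqref{canc}, the first integral is
$-\frac12D_G(u)+\frac12C_b\iint|z|^\gamma G_*M_*u^2$. We split the second one, and
use that $|z|^\gamma(1+|z|^{2s})\lesssim1+|z|^\gamma$.

Where $|y|\le\la v_*\ra^{-1}$, the derivatives of $\Theta$ in $y$ of order $j\le2$
are $O(M_*\la v_*\ra^j)$. Hence, for a bounded vector $\zeta=\zeta(v,v_*)$,
\[
(\Theta-M_*)uu'\le\tfrac14M_*(u'-u)^2+(\zeta\cdot y)u^2+C|y|^2u^2 .
\]
On this set $\int b|y|^2d\sigma\lesssim\min\{|z|^2,|z|^{2s}\}$. By the symmetry
around $z$, $|\int by\,d\sigma|=|z|^{-1}\int b|y|^2d\sigma\lesssim1+|z|^{2s}$.

Where $|y|\ge\la v_*\ra^{-1}$, we have
$\int b\,d\sigma\lesssim\la v_*\ra^{2s}|z|^{2s}$. Moreover $\Theta\lesssim1$, because
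$|y|\le|z|\le\sqrt2|v-v'_*|$ gives $\la v'\ra\lesssim\la v\ra\la v'_*\ra$. We bound
$|uu'|$ by $u^2+u'^2$, and make the regular change of variables $v\to v'$ in the
last term.
\end{proof}

We say that $G=G(v)$ satisfies $(C_\delta)$ if $G\ge0$ and the set
$\{|v|\le1:\ G\ge\delta/20\}$ has measure at least $1$. Put
\[
\cA(a)=\int\la\xi\ra^{-3-\gamma-s}\big|\widehat{\la v\ra^6a}(\xi)\big|\,d\xi .
\]

\begin{prop}\label{p-coer}
If $G=M+a$ satisfies $(C_\delta)$, then for $\ell\ge0$,
\begin{equation}\label{coer}
(\Gamma(G,g),\la v\ra^{2\ell}g)\le-c_\delta\|\la v\ra^{\ell+\gamma/2}g\|_{H^s}^2
+C_{\delta,\ell}\big(1+\cA(a)^2\big)\|\la v\ra^\ell g\|^2,
\end{equation}
and
\begin{equation}\label{barrier}
\Gamma(G,M)\ge-C_*\big(1+\cA(a)\big)M .
\end{equation}
\end{prop}

\begin{proof}
Let $u=\la v\ra^\ell g$, $\tilde u=\la v\ra^{\gamma/2}u$, and let $H$ be the
indicator function of the set in $(C_\delta)$. For $|v_*|\le1$ we have
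$|z|^\gamma\gtrsim\la v\ra^\gamma\sim\la v'\ra^\gamma$ and
$|\la v'\ra^{\gamma/2}-\la v\ra^{\gamma/2}|\lesssim\theta$. Therefore
\[
\iiint bH_*(\tilde u'-\tilde u)^2\lesssim\delta^{-1}D_G(u)+\|u\|^2 .
\]
By \cite{ADVW}, the left side dominates a multiple of
\[
\int|\hat{\tilde u}(\xi)|^2\int b\Big(\frac\xi{|\xi|}\cdot\sigma\Big)
\big(\hat H(0)-|\hat H(\xi^-)|\big)d\sigma d\xi .
\]
For a suitable phase $\omega$,
$\hat H(0)-|\hat H(\xi)|=\int H(1-\cos(v\cdot\xi+\omega))dv\gtrsim\min\{1,|\xi|^2\}$.
It follows that $D_G(u)\ge c\delta\|\tilde u\|_{H^s}^2-C\|u\|^2$.

Next, $\int\la v\ra^2G\,dv\lesssim1+\cA(a)$, since the Fourier transform of
$\la v\ra^{-4}$ decays exponentially. Let $\Phi_0=|z|^\gamma\chi(z)$, so that
$|\hat\Phi_0|\lesssim\la\xi\ra^{-3-\gamma}$. As $G\ge0$, the last term in Lemma
\ref{l-sign} is at most a multiple of
\[
(1+\cA(a))\|u\|^2+\Big|\int\big(\Phi_0*\la v\ra^6a\big)\tilde u^2dv\Big| .
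\]
By Plancherel's formula and
$\la\xi_1+\xi_2\ra^s\lesssim\la\xi_1\ra^s+\la\xi_2\ra^s$, the last integral is
$O(\cA(a)\|\tilde u\|_{H^s}\|u\|)$. This proves \eqref{coer}.

Finally, $\mu(v+y)+\mu(v-y)\ge2\mu(v)e^{-|y|^2/2}$. So \eqref{carl} and \eqref{carl2}
give $Q(MG,\mu)\ge-C\mu\,(G*|z|^{-\eta})$. We have
$G*|z|^{-\eta}\lesssim\int G\,dv+(\chi|z|^{-\eta})*\la v\ra^6G\lesssim1+\cA(a)$,
because the Fourier transform of $\chi|z|^{-\eta}$ is $O(\la\xi\ra^{-3-\gamma-2s})$.
\end{proof}

\subsection{Upper bound in Fourier variables}
Set
\[
\cK(\xi,\xi_1)=(\la\xi\ra+\la\xi_1\ra)^{2s}\la\xi_1\ra^{-3/2-\kappa},
\]
and note that $3/2+\kappa>2s$.

\begin{prop}\label{p-struct}
For every polynomial $P(v)$ there is a finite decomposition
\begin{equation}\label{decomp}
P\,\Gamma(f,g)=\sum_\beta\cT_\beta(f,v^\beta g),
\end{equation}
in which each operator has the form
\begin{equation}\label{class}
\begin{gathered}
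\widehat{\cT(f,g)}(\xi)=\iint A(\xi,\xi_1,\omega)\hat f(\xi_1-\omega)
\hat g(\xi-\xi_1)\,d\omega d\xi_1,\\
|A|\le C_N\la\omega\ra^{-N}\cK(\xi,\xi_1)\quad\text{for all }N .
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
For $S\in\mathcal S(\RR^3)$ and $\Psi=z^\beta|z|^\gamma\la z\ra^{-2n}$, define
\[
(\cT_{b,\Psi,S}(f,g),h)=\iiint b\,\Psi(z)f_*g\,(S'_*h'-S_*h),\qquad
\mathcal R_{\Psi,S}(f,g)=g\,\Psi*(Sf).
\]
Thus $\Gamma=\cT_{b,|z|^\gamma,M}$.

\emph{Step 1: reduction to a decaying $\Psi$.} The identities $v'=2v-z-v'_*$ and
$v=2v-z-v_*$ give
\[
v_j\cT_{b,\Psi,S}(f,g)=2\cT_{b,\Psi,S}(f,v_jg)-\cT_{b,z_j\Psi,S}(f,g)
-\cT_{b,\Psi,v_jS}(f,g),
\]
which removes $P$. Now put $\tilde\Psi=\Psi\la z\ra^{-2}$ and
$\tilde b=b/\cos^2\frac\theta2\sim b$. Since $b|z|^2=\tilde b|v-v'_*|^2$,
\begin{align*}
b\Psi(S'_*h'-S_*h)={}&b\tilde\Psi(S'_*h'-S_*h)
+\tilde b\tilde\Psi\big(|v-v'_*|^2S'_*h'-|v-v_*|^2S_*h\big)\\
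&+(\tilde b-b)\tilde\Psi|v-v_*|^2S_*h .
\end{align*}
We expand the squares, absorb the powers of $v'_*$ and $v_*$ in $S$, and put the
powers of $v$ on $g$. As $\tilde b-b$ is integrable, we obtain operators of the types
$\cT$ and $\mathcal R$ with $\tilde\Psi$ in place of $\Psi$. For
$\mathcal R_{\Psi,S}$, the same is achieved by expanding $\la v-v_*\ra^2$. After
finitely many steps, $2n\ge|\beta|+5$ in every term. A dyadic decomposition in $z$
then gives
\begin{equation}\label{psi}
|\nabla^j\hat\Psi(\xi)|\lesssim\la\xi\ra^{-e-j},\quad j\le2,\qquad
e:=\tfrac32+\kappa-2s=\min\{3+\gamma,\,2-2s\}\in(0,2).
\end{equation}
In particular $\mathcal R_{\Psi,S}$ has the form \eqref{class}.

\emph{Step 2: the kernel.} Write $S$ as a Fourier integral and use
$v'_*=v+v_*-v'$. Bobylev's formula \cite[Appendix]{ADVW} shows that
$\cT_{b,\Psi,S}$ is given by \eqref{class} with
$A=c\,\hat S(\omega)K(\xi+\omega,\xi_1)$, where
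\[
K(\xi,\xi_1)=\int b\Big(\frac\xi{|\xi|}\cdot\sigma\Big)
\big[\hat\Psi(\xi_1-\xi^-)-\hat\Psi(\xi_1)\big]d\sigma .
\]
With $\varrho=\la\xi_1\ra$, it remains to prove
$|K|\lesssim\varrho^{-e}(1+|\xi|/\varrho)^{2s}$.

On $\{|\xi^-|\le\varrho/2\}$, we use Taylor's formula. By symmetry, $\xi^-$ may be
replaced by $\xi\sin^2\frac\theta2$ in the linear term. This part is therefore at most
\[
C\varrho^{-e}\Big(\frac{|\xi|}\varrho+\frac{|\xi|^2}{\varrho^2}\Big)
\int_0^{\min\{\pi/2,\,C\varrho/|\xi|\}}\theta^{1-2s}d\theta
\lesssim\varrho^{-e}\Big(1+\frac{|\xi|}\varrho\Big)^{2s}.
\]
On $\{|\xi^-|\ge\varrho/2\}$, we have $\int b\,d\sigma\lesssim(|\xi|/\varrho)^{2s}$.
This suffices, except for the term $\hat\Psi(\xi_1-\xi^-)$ on the set
$|\xi_1-\xi^-|\le\varrho/4$. There $b\lesssim(|\xi|/\varrho)^{2+2s}$, and $\xi^-$
runs over a sphere of radius $|\xi|/2$. Since $e<2$, the contribution is
$O\big((|\xi|/\varrho)^{2+2s}|\xi|^{-2}\varrho^{2-e}\big)$, as required.
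\end{proof}

\section{Functional estimates in full space}\label{s3}

In Sections \ref{s3}--\ref{s5}, $\alpha$ is fixed and
$m=\alpha r>m_c:=\alpha r_c(\alpha)$. In the estimates, $T\le1$, and $\vt>0$ denotes
a small constant which may be decreased finitely many times.

\subsection{Weights and norms}
Let $\lambda=2\kappa\in(0,1]$ if $\kappa>0$ and $\alpha>2s$, and let $\lambda=0$
otherwise. Then
\[
m_c-s\lambda=\Big(\frac32-\kappa\Big)\alpha\quad\text{if }\lambda>0,\qquad
m_c=\frac32\alpha+(-\kappa)^+\quad\text{if }\lambda=0 .
\]
In both cases $m_c-s\lambda\ge\alpha$ and $s\lambda<\min\{1,\alpha\}$. Fix
$\epsilon>0$ such that
\begin{equation}\label{eps}
m_c+9\epsilon\le m,\qquad \nu:=s\lambda+2\epsilon\le\min\{1,\alpha\}.
\end{equation}
Then $m-\nu\ge\alpha$. We introduce the Fourier multipliers
\[
\Lambda=(\la\xi\ra^{2\alpha}+|k|^2)^{1/(2\alpha)},\qquad
d=\big(\la\xi\ra^{2s}+\Lambda^\alpha\la\xi\ra^{-1-\epsilon}\big)^{1/2}.
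\]
We have $\Lambda^m\sim\la\xi\ra^m+|k|^r$ and
$\Lambda^{c_0}\le d\lesssim\Lambda^2$, where $c_0=s\alpha/4$. Define
\begin{equation}\label{defY}
\begin{aligned}
\|g\|_{Y^{n,\ell}_T}={}&\|\Lambda^ng\|_{L^\infty_TL^2}
+\|\la v\ra^\ell g\|_{L^\infty_TL^2}\\
&+\|\la v\ra^{\gamma/2}d\Lambda^ng\|_{L^2_TL^2}
+\|\la v\ra^{\ell+\gamma/2}g\|_{L^2_TL^2_xH^s_v},
\end{aligned}
\end{equation}
and the norms without weight
\[
\|g\|_{Z^n}=\|\Lambda^ng\|_{L^\infty_TL^2}+\|d\Lambda^ng\|_{L^2_TL^2},\qquad
\|g\|_{Z_*}=\|g\|_{L^\infty_TL^2}+\|g\|_{L^2_TL^2_xH^s_v}.
\]

Each of our positive symbols $w(k,\xi)$ satisfies
$|\partial_\xi^\beta w|\le C_\beta w$ uniformly in $k$. Hence
$\|\la v\ra^jw(D)g\|\sim\|w(D)\la v\ra^jg\|$ is the norm of the Sobolev space with
weight $\la v\ra^jw$ for the Euclidean metric on the $(v,\xi)$ space, and pointwise
inequalities between sums of such weights imply the same inequalities between norms,
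see \cite[Section 2.6]{Ler}. Distinguishing whether
$\la v\ra^{N+|\gamma|/2}\le\Lambda^c$ or not, we obtain, for $0<c\le1$ and
$\ell\ge\ell(n,N,c)$,
\begin{equation}\label{interp}
\|v^\beta g\|_{Z^{n-c}}\lesssim\|g\|_{Y^{n,\ell}_T},\qquad|\beta|\le N .
\end{equation}
Since $d\Lambda^{-c/2}\lesssim d^{1-c/4}$, H\"older's inequality also gives
\begin{equation}\label{lower}
\|d\Lambda^{n-c}v^\beta g\|_{L^2_TL^2}^2\lesssim T^{c/4}\|g\|_{Y^{n,\ell}_T}^2,
\qquad|\beta|\le N,\quad\ell\ge\ell(n,N,c/2).
\end{equation}

The energy will be defined by the even symbol $W_n\sim\Lambda^n$ given by
\[
W_n^2=\Lambda^{2n}(3+\Lambda^{-\alpha}\phi),\qquad
\phi=\frac{k\cdot\xi}{\la\xi\ra}\big(2-\la\xi\ra^{-\epsilon}\big).
\]

\begin{lemm}\label{l-W}
We have $|\nabla_kW_n|\lesssim\Lambda^{n-\alpha}$ and
$|\partial_\xi^\beta W_n|\lesssim\Lambda^n\la\xi\ra^{-|\beta|}$. Moreover, with
$c_1=\min\{\alpha,1+2s-\alpha\}>0$,
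\[
k\cdot\nabla_\xi W_n^2\ge\epsilon\Lambda^{2n+\alpha}\la\xi\ra^{-1-\epsilon}
-Cd^2\Lambda^{2n-c_1}.
\]
\end{lemm}

\begin{proof}
The first two bounds follow by differentiation. Next,
\[
k\cdot\nabla_\xi\phi=\big(2-\la\xi\ra^{-\epsilon}\big)
\frac{|k|^2\la\xi\ra^2-(k\cdot\xi)^2}{\la\xi\ra^3}
+\epsilon\frac{(k\cdot\xi)^2}{\la\xi\ra^{3+\epsilon}}
\ge\epsilon\frac{|k|^2}{\la\xi\ra^{1+\epsilon}}
=\epsilon\frac{\Lambda^{2\alpha}-\la\xi\ra^{2\alpha}}{\la\xi\ra^{1+\epsilon}} .
\]
The negative term, and the terms in which $\Lambda$ is differentiated, are covered by
\[
|k\cdot\nabla_\xi\log\Lambda|\le\la\xi\ra^{2\alpha-1}\Lambda^{-\alpha}
\le\la\xi\ra^{2s}\Lambda^{-c_1}.\qedhere
\]
\end{proof}

\subsection{Trilinear estimate}
For $p_3=p_1+p_2$, write $\Lambda_i=\Lambda(p_i)$, $R_i=\la\xi_i\ra$, $d_i=d(p_i)$
and $\uR=\min\{R_2,R_3\}$. The indices $\min$ and $\max$ refer to $i=1,2,3$. The two
largest $\Lambda_i$ are comparable, and so are the two largest $R_i$. In particular
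\begin{equation}\label{RR}
R_{\max}/\uR\lesssim R_1/R_{\min}.
\end{equation}
The threshold enters through the inequality
\begin{equation}\label{key}
\Lambda_{\min}^{3\alpha/2}R_1^{-\kappa}d_1^{-\lambda}(R_{\min}/R_1)^{3/2-s}
\le\Lambda_{\min}^{m_c-s\lambda+\epsilon}.
\end{equation}
Indeed, if $\lambda>0$, then
$R_1^{-\kappa}d_1^{-2\kappa}\le\Lambda_1^{-(\alpha-\epsilon)\kappa}$. If
$\lambda=0$ and $\kappa>0$, the inequality is obvious. If $\kappa\le0$, use
$|\kappa|\le3/2-s$ and $R_{\min}\le\Lambda_{\min}$.

Let $f^\sharp(k,\xi)=\int\la\omega\ra^{-N}|\hat f(k,\xi-\omega)|d\omega$, with $N$
large.

\begin{lemm}\label{l-tri}
If $0\le\fm(p_1,p_2)\lesssim\Lambda_1^{n_1}\Lambda_2^{n_2}\Lambda_{\min}^{-m}
(\Lambda_{\min}/\uR)^\nu$, then
\begin{multline*}
\int_0^T\!\!\iint\fm\,\cK(\xi_3,\xi_1)f^\sharp(p_1)|\hat g(p_2)||\hat h(p_3)|
\,dp_1dp_2dt\\
\lesssim T^\vt\|f\|_{Z^{n_1-\vt}}\|g\|_{Z^{n_2-\vt}}\|\Lambda^{-\vt}h\|_{Z_*}.
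\end{multline*}
\end{lemm}

\begin{proof}
A translation of $\xi$ by $\omega$ changes $\Lambda$ and $d$ by a factor at most
$C\la\omega\ra^C$. So we may replace $f^\sharp$ by $|\hat f|$. Let $u_1,u_2,u_3$ be
pieces of $f,g,h$ on which $\Lambda_i$ and $R_i$ have fixed dyadic sizes. Since
$|k|\le\Lambda^\alpha$, the Cauchy--Schwarz inequality in $\xi$ and then in $k$ bounds
their contribution, without the factor $\fm$, by a multiple of
\[
I=\Lambda_{\min}^{3\alpha/2}(R_{\min}/R_1)^{3/2}R_1^{-\kappa}R_{\max}^{2s}
\int_0^T\|u_1\|\|u_2\|\|u_3\|\,dt .
\]
Normalize $\|u_1\|_{Z^0}=\|u_2\|_{Z^0}=\|u_3\|_{Z_*}=1$. We estimate the time
integral in two ways.

First, put $u_1$ in $L^{2/\lambda}_T$. Among $u_2$ and $u_3$, put the one with the
larger $R_i$ in $L^2_T$ and the other in $L^{2/(1-\lambda)}_T$. The integral is
$O(d_1^{-\lambda}R_{\max}^{-s}\uR^{-s(1-\lambda)})$, so \eqref{RR} and \eqref{key}
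give
\[
I\lesssim\Lambda_{\min}^{m_c-s\lambda+\epsilon}\uR^{s\lambda}.
\]
Secondly, one of $\Lambda_1,\Lambda_2$ is comparable with $\Lambda_{\max}$, so the
integral is $O(T^{1/2}\Lambda_{\max}^{-c_0})$. By \eqref{RR} and $3/2+\kappa>2s$,
\[
I\lesssim T^{1/2}\Lambda_{\max}^{-c_0}\Lambda_{\min}^{3\alpha/2}R_{\min}^{-\kappa}
\uR^{2s}\le T^{1/2}\Lambda_{\max}^{-c_0}\Lambda_{\min}^6\uR^2 .
\]
Take the geometric mean with exponents $1-\epsilon$ and $\epsilon$. By \eqref{eps},
\[
I\lesssim T^{\epsilon/2}\Lambda_{\max}^{-c_0\epsilon}\Lambda_{\min}^m
(\uR/\Lambda_{\min})^\nu .
\]
For given $\Lambda_{\max}$, the number of triples of pieces is at most a power of
$\log(2\Lambda_{\max})$. The lemma follows with $\vt=c_0\epsilon/4$.
\end{proof}

\begin{lemm}\label{l-A}
Let $\cA_a(t)=\sup_x\cA(a(t,x,\cdot))$. If $\ell$ is large, then
$\|\cA_a\|_{L^2_T}\lesssim T^\vt\|a\|_{Y^{m,\ell}_T}$.
\end{lemm}

\begin{proof}
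A dyadic piece $u_1$ of $\la v\ra^6a$ contributes at most
$C\Lambda_1^{3\alpha/2}R_1^{s-\kappa}\|u_1\|$. If $\|u_1\|_{Z^0}=1$, then
$\|u_1\|_{L^2_TL^2}\lesssim\min\{d_1^{-\lambda}R_1^{-s(1-\lambda)},T^{1/2}\}$. As in
\eqref{key}, the $L^2_T$ norm of the contribution is at most
$C\min\{\Lambda_1^{m_c+\epsilon},T^{1/2}\Lambda_1^7\}
\lesssim T^{\epsilon/2}\Lambda_1^{m-\epsilon}$. We sum and use \eqref{interp}.
\end{proof}

\subsection{Estimation of commutators}
Write $Y=Y^{m,\ell}_T$, $Y'=Y^{\alpha,\ell_1}_T$ and
$\cW_{n,l}=W_n^2+\la v\ra^{2l}$. We first choose the even integer $\ell_1$, and then
$\ell_0\ge\ell_1+2$, so large that the applications of \eqref{interp} and
\eqref{lower} in this section and the next are valid for $\ell\ge\ell_0$.

\begin{prop}\label{p-comm}
Let $(n,l)=(m,\ell)$ or $(\alpha,\ell_1)$, and let $G=M+a$. Then
\begin{gather}
\int_0^T\big|\big(W_n\Gamma(G,g)-\Gamma(G,W_ng),W_ng\big)\big|dt
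\lesssim T^\vt(1+\|a\|_Y)\|g\|_{Y^{n,l}_T}^2,\label{c1}\\
\int_0^T|(\Gamma(f,M),\cW_{n,l}h)|dt
\lesssim T\|f\|_{Y^{n,l}_T}\|h\|_{Y^{n,l}_T},\label{c2}\\
\int_0^T|(\Gamma(f,g),\cW_{\alpha,\ell_1}h)|dt
\lesssim T^\vt\|f\|_{Y'}\|g\|_Y\|h\|_{Y'}.\label{c3}
\end{gather}
\end{prop}

\begin{proof}
For \eqref{c1}, use \eqref{decomp} with $P=1$. The difference
$v^\beta W_n-W_nv^\beta$ is a linear combination of the operators
$(\partial_\xi^{\beta'}W_n)v^{\beta-\beta'}$, $0\ne\beta'\le\beta$. So the part
containing $a$ is bounded by finitely many integrals as in Lemma \ref{l-tri}, for the
functions $a$, $v^\beta g$, $W_ng$, with
\[
\fm=|W_n(p_3)-W_n(p_2)|+\Lambda_2^n/R_2 .
\]
We check the assumption of the lemma with $(n_1,n_2)=(m,n)$. If
$\Lambda_1\ll\Lambda_2$, then $\Lambda_{\min}=\Lambda_1$. By Lemma \ref{l-W} and
$\nu\le\min\{1,\alpha\}$,
\[
\fm\lesssim\Lambda_2^n\big((\Lambda_1/\Lambda_2)^\alpha+\min\{1,R_1/R_2\}\big)
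\lesssim\Lambda_2^n(\Lambda_1/\uR)^\nu .
\]
If $\Lambda_1\gtrsim\Lambda_2$, then $\uR\lesssim\Lambda_{\min}$ and
$\fm\lesssim\Lambda_1^n\le\Lambda_1^m\Lambda_2^n\Lambda_{\min}^{-m}$, as $n\le m$.
We conclude by \eqref{interp}.

In the part containing $M$, we have $k_1=0$ and the kernel is
$O(\la\xi\ra^{2s}\la\xi_1\ra^{-N})$ for every $N$. By Lemma \ref{l-W} and Young's
inequality, this part is at most
$C\sum_\beta\|\la\xi\ra^{s-1/2}\Lambda^nv^\beta g\|^2$. Since
$\la\xi\ra^{s-1/2}\le d^{1/2}\le d\Lambda^{-c_0/2}$, \eqref{lower} applies.

For \eqref{c2}, note that $\cK(\xi,\xi_1)\lesssim\la\xi-\xi_1\ra^{2s}$. Hence
Proposition \ref{p-struct} gives $\|\Lambda^jP\,\Gamma(f,M)\|\lesssim\|\Lambda^jf\|$
for every polynomial $P$ and every $j\ge0$.

For \eqref{c3}, observe that if $j\in\{0,\alpha\}$, then $\fm=\Lambda_3^j$ satisfies
the assumption of Lemma \ref{l-tri} with $(n_1,n_2)=(j,m)$. If
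$\Lambda_1\gtrsim\Lambda_3$, this holds because $\uR\lesssim\Lambda_{\min}$. If
$\Lambda_1\ll\Lambda_3\sim\Lambda_2$, it holds because
$(\Lambda_1/\Lambda_2)^{m-\nu-j}\lesssim1$. The case $j=\alpha$ bounds
$(W_\alpha\Gamma(f,g),W_\alpha h)$. The case $j=0$, with $P=\la v\ra^{\ell_1+2}$,
bounds $(P\,\Gamma(f,g),\la v\ra^{\ell_1-2}h)$, since
$\|\la v\ra^{\ell_1-2}h\|_{Z_*}\lesssim\|h\|_{Y'}$. The weights depending on $\ell_1$
fall on $g$ only, which justifies the order in which $\ell_1$ and $\ell_0$ were chosen.
\end{proof}

\section{Local existence}\label{s4}

\subsection{The linear problem}
Let $\mathcal H=-\Delta_x-\Delta_v+|v|^2/4-3/2$, so that $\mathcal H\ge0$ and
$\mathcal HM=0$. For $0\le\tau\le1$ and $G=M+a$, consider
\begin{equation}\label{lin}
\partial_tg+v\cdot\nabla_xg+\tau\mathcal Hg=\Gamma(G,g)+S,\qquad g|_{t=0}=g_0 .
\end{equation}

\begin{prop}\label{p-energy}
Assume that $G$ satisfies $(C_\delta)$ for almost all $(t,x)$, and that
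$T^\vt(1+\|a\|_Y)$ is small in terms of $\delta$. Let $(n,l)=(m,\ell)$ or
$(\alpha,\ell_1)$. Then smooth solutions of \eqref{lin} satisfy, uniformly in $\tau$,
\begin{equation}\label{energy}
\|g\|_{Y^{n,l}_T}^2\le C_\delta\Big(\|\Lambda^ng_0\|^2+\|\la v\ra^lg_0\|^2
+\int_0^T|(S,\cW_{n,l}g)|dt\Big).
\end{equation}
\end{prop}

\begin{proof}
Take the scalar product of \eqref{lin} with $\cW_{n,l}g$. The transport operator
commutes with $\la v\ra^l$, and it is $-k\cdot\nabla_\xi$ in Fourier variables. Its
contribution to the left side is $\frac12((k\cdot\nabla_\xi W_n^2)g,g)$, which is
bounded below by Lemma \ref{l-W}. The identity
$\nabla u\cdot\nabla(w^2u)=|\nabla(wu)|^2-|\nabla w|^2u^2$, used in $v$ and in $\xi$,
shows that $(\mathcal Hg,\cW_{n,l}g)\ge-C(g,\cW_{n,l}g)$. Next,
\begin{multline*}
(\Gamma(G,g),\cW_{n,l}g)=(\Gamma(G,W_ng),W_ng)+(\Gamma(G,g),\la v\ra^{2l}g)\\
+\big(W_n\Gamma(G,g)-\Gamma(G,W_ng),W_ng\big).
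\end{multline*}
We apply \eqref{coer} to the first two terms. The total dissipation is a multiple of
\[
\|\Lambda^{n+\alpha/2}\la\xi\ra^{-(1+\epsilon)/2}g\|^2
+\|\la v\ra^{\gamma/2}W_ng\|_{L^2_xH^s_v}^2
+\|\la v\ra^{l+\gamma/2}g\|_{L^2_xH^s_v}^2,
\]
whose time integral controls the square of the second line of \eqref{defY}. By
\eqref{lower}, Lemma \ref{l-A} and \eqref{c1}, the time integrals of all error terms
are at most
$C_\delta\big(T^\vt(1+\|a\|_Y)+T^{2\vt}\|a\|_Y^2\big)\|g\|_{Y^{n,l}_T}^2$. They are
absorbed by the left side.
\end{proof}

In case (i) of Theorem \ref{th-local}, call $a$ \emph{admissible} if
$M+a\ge\delta M/2$. In case (ii), call it admissible if $M+a\ge0$ and
$\|a\|_{L^\infty_{t,x}L^2_v}\le1/100$. Since $M>0.19$ on the unit ball, either
condition implies $(C_\delta)$.

\begin{lemm}\label{l-lin}
Let $g_0$ be as in Theorem \ref{th-local}, let $a\in Y$ be admissible, and let
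$T^\vt(1+\|a\|_Y)$ be small. Then \eqref{lin}, with $\tau=0$ and $S=\Gamma(a,M)$, has
a solution such that
\begin{equation}\label{linbound}
\|g\|_Y\le C_1\big(\|g_0\|_{X^{r,m}_\ell}+T\|a\|_Y\big).
\end{equation}
It satisfies $M+g\ge0$, and $M+g\ge\delta M/2$ in case {\rm(i)}.
\end{lemm}

\begin{proof}
Let $\tau>0$, and replace $a$ and $g_0$ by $a_\tau=e^{-\tau\mathcal H}a$ and
$e^{-\tau\mathcal H}g_0$. By Mehler's formula, $e^{-\tau\mathcal H}$ preserves
positivity, fixes $M$, is uniformly bounded on our spaces, and is a contraction of
$L^\infty_xL^2_v$. So the assumptions are preserved. The coefficient
$G_\tau=M+a_\tau$ is smooth in $(x,v)$ and decays rapidly in $v$. By
\cite[Propositions 2.2 and 3.1]{AMUXY},
\[
|(\Gamma(f,g),h)_{L^2_v}|\lesssim\|f\|_{W^{1,\infty}_v}\|g\|_{H^s_v}\|h\|_{H^s_v},
\]
so $\Gamma(G_\tau,\cdot)$ is of lower order than $\mathcal H$. The transport operator
is skew-symmetric and bounded on the form domain of $\mathcal H$. Lions' theorem and
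parabolic regularity give a solution $g_\tau$ of \eqref{lin}, all of whose derivatives
in $(x,v)$ lie in $L^2$ with any polynomial weight in $v$. By \eqref{energy} and
\eqref{c2}, it satisfies \eqref{linbound}.

Let $\delta'=\delta$ in case (i) and $\delta'=0$ in case (ii), and put
\[
U=\delta'\exp\Big(-C_*\int_0^t(1+\cA_{a_\tau})\Big)M-(M+g_\tau).
\]
By \eqref{barrier} and $\Gamma(M,M)=0$, we have
$(\partial_t+v\cdot\nabla_x+\tau\mathcal H)U\le\Gamma(G_\tau,U)$. Also
$U^+\le|g_\tau|$ and $U^+(0)=0$. Since $G_\tau\ge0$, \eqref{weak} gives
$(\Gamma(G_\tau,U),U^+)\le(\Gamma(G_\tau,U^+),U^+)$. Hence \eqref{coer} and
Gronwall's lemma yield $U^+=0$. The exponential factor is at least $1/2$ by Lemma
\ref{l-A}.

As $\tau\to0$, $\la v\ra^2a_\tau\to\la v\ra^2a$ strongly in $L^2_{t,x,v}$. So a weak
limit of $g_\tau$ has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{th-local}}
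Let $g^0=0$, and let $g^{j+1}$ be given by Lemma \ref{l-lin} with $a=g^j$. If $T$ is
small, then by induction $\|g^j\|_Y\le2C_1\|g_0\|_{X^{r,m}_\ell}$ and $g^j$ is
admissible. In case (ii), this uses $H^r_x\subset L^\infty_x$ and the smallness of
$g_0$. The difference $w^j=g^{j+1}-g^j$ solves
\[
\partial_tw^j+v\cdot\nabla_xw^j=\Gamma(M+g^j,w^j)+\Gamma(w^{j-1},M+g^j),\qquad
w^j(0)=0\quad(j\ge1).
\]

The estimate \eqref{energy} with $(n,l)=(\alpha,\ell_1)$ applies to $w^j$, although
$w^j$ is only known to be in $Y$. Indeed, apply it to $\chi(\Lambda/N)w^j$ and let
$N\to\infty$. The commutator with the transport operator has symbol
$O(\la\xi\ra^{2s}\Lambda^{-c_1})$, supported where $\Lambda\sim N$. The collision
terms converge by Proposition \ref{p-struct} and the proof of \eqref{c3}, which leaves
a factor $\Lambda^{-\vt}$ to spare in each argument.

Thus \eqref{c2} and \eqref{c3} give
$\|w^j\|_{Y'}\le C_\delta T^\vt(1+\|g^j\|_Y)\|w^{j-1}\|_{Y'}
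\le\frac12\|w^{j-1}\|_{Y'}$. The sequence converges in $Y'$ to an admissible solution
$g$, with the stated bound in $Y$.

If $\tilde g\in Y$ is any other solution, then $w=g-\tilde g$ solves \eqref{lin} with
$\tau=0$, $G=M+g$ and $S=\Gamma(w,M+\tilde g)$. The same estimates give
\begin{equation}\label{lip}
\|g-\tilde g\|_{Y'}\le C_\delta\|g(0)-\tilde g(0)\|_{X^{1,\alpha}_{\ell_1}}
\end{equation}
if $T^\vt(1+\|g\|_Y+\|\tilde g\|_Y)$ is small. Here $(C_\delta)$ is needed only for
$M+g$. Repeating this on consecutive intervals proves uniqueness. \qed

\section{Global solutions}\label{s5}

We use the following theorem of Strain \cite[Theorem 1.1]{Str}, which holds under
\eqref{hyp}. Let $\varpi=\la v\ra^\eta$ if $\eta>0$, and $\varpi=\la v\ra$ if
$\eta=0$. For $N\ge4$ and $l\ge0$, put
\[
\mathcal E(g)=\sum_{|\beta|+|\beta'|\le N}
\|\varpi^{l-|\beta'|}\partial_x^\beta\partial_v^{\beta'}g\| .
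\]
\emph{If $\mathcal E(g_0)$ is small enough and $F_0\ge0$, then \eqref{eqg} has a
global solution with $F\ge0$ and $\mathcal E(g(t))\le C\mathcal E(g_0)$ for all
$t\ge0$.}

\begin{proof}[Proof of Theorem \ref{th-global}]
Fix $N$ and $l$ so large that $\sup_t\mathcal E(g)$ controls the norms of $g$ in
$Y^{m,\ell_0}_1$ and in $L^\infty_{t,x}L^2_v$. Let $m_j=m+jc_0/2$. Choose $J$, and
then $\ell$, so large that
\[
\mathcal E(g)\lesssim\|\Lambda^{m_J}g\|+\|\la v\ra^\ell g\|,
\]
and that Theorem \ref{th-local} and \eqref{interp} apply at the levels
$m_0,\dots,m_J$. The same $\epsilon$ serves in \eqref{eps} at all these levels.

Let $\varepsilon_0=\|g_0\|_{X^{r,m}_\ell}$ be small. The local solution exists on an
interval $[0,T]$ independent of $\varepsilon_0$. Since $d\ge\Lambda^{c_0}$,
\eqref{interp} gives $\|\Lambda^{m_1}g\|_{L^2_TL^2}\lesssim\varepsilon_0$. Hence at
some time $t_1\le T$,
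\[
\|\Lambda^{m_1}g(t_1)\|+\|\la v\ra^\ell g(t_1)\|\lesssim\varepsilon_0,
\]
with $F(t_1)\ge0$, and with $F(t_1)\ge\delta\mu/2$ if $r\le3/2$. We start again from
$t_1$ at the level $m_1$, and so on. After $J$ steps we reach a time $t_J$ with
$\mathcal E(g(t_J))\lesssim\varepsilon_0$ and $F(t_J)\ge0$. From there we continue by
Strain's theorem.

The resulting solution has the stated bound and belongs to $Y^{m,\ell_0}_T$ for every
$T$. It satisfies $(C_{2^{-J}\delta})$ at all times, so uniqueness follows from
\eqref{lip}.
\end{proof}

\section{Norm inflation}\label{s6}

In this section we work with \eqref{eqF}. The constants do not depend on the large
parameters $K_1$ and $V$, which are frequencies in $x$ and in $v$.

\subsection{Approximate solutions and stability}
For $K_1\ge1$ and $V\ge2$, put $L=V^{2s}\log V$ and
\[
\|f\|_E=\sup_{v_0\in\RR^3,\ \varrho\ge1/V}\ \min\{\varrho,1\}^{-\eta}
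\int_{|v-v_0|\le\varrho}\sup_x|f(x,v)|\,dv .
\]
This is a Morrey version of the potential norm of \cite{CNY}. For $Z=E$ or
$Z=L^1=L^1(\RR^6)$, set
\[
\|f\|_{Z,j}=\sum_{|\beta|+|\beta'|\le j}K_1^{-|\beta|}V^{-|\beta'|}
\|\partial_x^\beta\partial_v^{\beta'}f\|_Z .
\]

\begin{lemm}\label{l-bil}
For every $j\ge0$,
\begin{align}
\|Q(f,g)\|_{Z,j}&\lesssim L\|f\|_{E,j+5}\|g\|_{Z,j+5}
\qquad(Z=E\text{ or }L^1),\label{b1}\\
\|Q(f,g)\|_{L^1,j}&\lesssim L\|f\|_{L^1,j}\|g\|_{E,j+5}.\label{b2}
\end{align}
For $j=0$, \eqref{b2} holds at each fixed $x$ with $L^1_v$ in place of $L^1$.
\end{lemm}

\begin{proof}
By the Leibniz rule we may take $j=0$. Let
\[
g^\star(x,v)=\sum_{|\beta|\le2}V^{-|\beta|}\sup_{|y|\le1/V}
|\partial_v^\beta g(x,v+y)| .
\]
The embedding $W^{3,1}\subset L^\infty$ on balls of radius $2/V$ gives
$\|g^\star\|_Z\lesssim\|g\|_{Z,5}$ and $g^\star\lesssim V^{3-\eta}\|g\|_{E,5}$. Put
$\mathcal V=V^{2s}|z|^{-\eta}+|z|^\gamma$. Summing over dyadic shells, we get
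\begin{equation}\label{pot}
\|\mathcal V*\sup\nolimits_xg^\star\|_{L^\infty}\lesssim L\|g\|_{E,5}.
\end{equation}
By \eqref{carl} and \eqref{carl2},
\[
|Q(f,g)|\lesssim(\mathcal V*|f|)\,g^\star+Q^+_V(|f|,|g|),
\]
where $Q_V^+$ is the gain term restricted to $|v'-v|\ge1/V$. The integral of the right
side in $v$ is $O(\iint\mathcal V(z)|f_*|g^\star)$. With \eqref{pot}, this proves both
estimates in $L^1$. It also bounds the first term in $E$.

Let $\bar f=\sup_x|f|$ and $\bar g=\sup_x|g|$, with $\|f\|_E=\|g\|_E=1$. It remains to
show that for $1/V\le\varrho\le1$ and dyadic $\rho\ge1/V$,
\begin{equation}\label{gain}
\iiint B\,\mathbf 1_{\{\rho\le|y|\le2\rho\}}\mathbf 1_{\{|v'-v_0|\le\varrho\}}
\bar f_*\bar g\lesssim\rho^{-2s}\varrho^\eta\log V ;
\end{equation}
the radii $\varrho\ge1$ are covered by the integral over all $v$. If
$\rho\le10\varrho$, then $|v-v_0|\lesssim\varrho$, and the integral in $\sigma$ is
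$O(\rho^{-2s}|z|^{-\eta})$ with $|z|\ge1/V$. Integration in $v_*$ and then in $v$
gives \eqref{gain}.

If $\rho>10\varrho$, then $|z|\sim|v_0-v_*|\gtrsim\rho$, and the integral in $\sigma$
is $O(\rho^{-2s}(\varrho/\rho)^2|v_0-v_*|^{-\eta})$. Since $(v-v')\perp(v'-v_*)$, the
point $v$ lies within $O(\varrho)$ of the plane through $v_0$ orthogonal to $v_0-v_*$,
and within $O(\rho)$ of $v_0$. This set is covered by $O(\rho^2/\varrho^2)$ balls of
radius $\varrho$. Integration in $v$ and then in $v_*$ gives \eqref{gain}.
\end{proof}

Let $S(t)f=f(x-tv,v)$, and define the terms of the Picard series by
\[
F^{(0)}=S(t)F_0,\qquad
F^{(n)}=\sum_{i+j=n-1}\int_0^tS(t-t')Q(F^{(i)},F^{(j)})(t')\,dt' .
\]
Let $F_\infty$ be $\mu$ or $0$. Assume that $F_0-F_\infty\in C_c^\infty$ and
\begin{equation}\label{small}
\|F_0\|_{E,j}\le C_jA\ \text{ for all }j,\qquad K_1T\le V,\qquad q:=TLA\le1 .
\end{equation}
Then $F^{(0)}-F_\infty$ and the $F^{(n)}$, $n\ge1$, are Schwartz functions. For
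$t\le T$, $S(t)$ is uniformly bounded in each norm $\|\cdot\|_{Z,j}$. If $\tilde F_0$
is a second datum of this kind, Lemma \ref{l-bil} and induction give
\begin{equation}\label{picard}
\|F^{(n)}\|_{E,j}\lesssim Aq^n,\qquad
\|F^{(n)}-\tilde F^{(n)}\|_{L^1,j}\lesssim q^n\|F_0-\tilde F_0\|_{L^1,j+5n}.
\end{equation}
We apply this with $\tilde F_0=F_\infty$, taking $A\ge1$ if $F_\infty=\mu$. It shows
that $F^a=\sum_{n\le J}F^{(n)}$, $J\ge1$, solves \eqref{eqF} up to an error
$\mathcal R$ with
\begin{equation}\label{res}
\|\mathcal R\|_{L^1_TL^1}\lesssim q^{J+1}\|F_0-F_\infty\|_{L^1,5J+5}.
\end{equation}

\begin{lemm}\label{l-stab}
Let $F=\mu+Mg$ be a classical solution on $[0,T]$. Let $F^a$, with $F^a-\mu$ in the
Schwartz class, have the same initial value and solve \eqref{eqF} up to an error
$\mathcal R$. Assume that $\|Q(f,F^a)\|_{L^1_v}\le CT^{-1}\|f\|_{L^1_v}$ for all $f$
and all $(t,x)$. Then $\|(F-F^a)(T)\|_{L^1}\lesssim\|\mathcal R\|_{L^1_TL^1}$.
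\end{lemm}

\begin{proof}
The difference $w$ solves
$\partial_tw+v\cdot\nabla_xw=Q(F,w)+Q(w,F^a)-\mathcal R$. Since $F\ge0$, we have
$\int\operatorname{sgn}(w)Q(F,w)dv\le0$. This is clear for a truncated $b$, and it
passes to the limit because $w$ is $C^2$ and decays rapidly in $v$. Let
$I_\varrho=\iint e^{-\la x\ra/\varrho}|w|$. Splitting the transport term at
$|v|=\varrho^{1/2}$, we get
\[
I_\varrho'\le(CT^{-1}+\varrho^{-1/2})I_\varrho+\|\mathcal R\|_{L^1}
+C\varrho^{-1}\|\la v\ra^8w\| .
\]
Apply Gronwall's lemma and let $\varrho\to\infty$.
\end{proof}

By \eqref{b2} and \eqref{picard}, the lemma applies to the partial sums of the Picard
series.

\subsection{Proof of Theorem \ref{th-ill}}

\emph{Step 1: parameters.} Let $V\to\infty$ and $K=V^\alpha$. If $\kappa>0$, take
$R=V^{(\alpha-2s)^+}$. If $\kappa\le0$, take $R=V^\rho$ with $\rho<1$ close to $1$.
In both cases $K\le RV^{2s}$, and both $V/R$ and
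\[
A_0=K^{3/2-r}R^{-\kappa}
\]
are positive powers of $V$. For $A_0$, this is the assumption $r<r_c(\alpha)$. Let
$N$ be a positive power of $V$, with an exponent so small that
\[
A:=A_0N^{-r-1}\ge\max\{N^2,\ A_0(R/V)^s\},\qquad N^2R\le V .
\]
Put $K_1=NK$, and define $T$ by $TV^{2s}A=N^{-r/2}$. Then
\begin{equation}\label{par}
T\to0,\qquad q=N^{-r/2}\log V,\qquad K_1T\le R/N .
\end{equation}

\emph{Step 2: the packet.} Let $V'=R(V/R)^{\eta/3}\ll V$. Put
\[
\Xi(v)=\sum_{j\in\mathbb Z^3,\ |j|\le V'/R}\chi\big(V(v-j/V')\big),\qquad
u=U\chi(Kx)\Xi(v),
\]
where the constant $U>0$ is fixed by $\|u\|=N^{-r/4}K^{-r}$. The bumps in $\Xi$ are
disjoint, lie in $|v|\le2/R$, and their number is comparable with $(V/R)^\eta$.
Counting them in balls gives
\[
\|\Xi\|^2\sim\|\Xi\|_{L^1_v}\sim V^{\eta-3}R^{-\eta},\qquad
\|\Xi\|_{E,j}\lesssim V^{\eta-3}.
\]
Since $V^{\alpha r}=K^r$, we have $\|u\|_{X^{r,\alpha r}_\ell}\lesssim N^{-r/4}$.
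Moreover $\|u\|_{L^1,j}\lesssim\|u\|_{L^1}$, and
\[
\|u\|_{E,j}\lesssim K^{3/2-r}R^{\eta-3/2}(R/V)^{(3-\eta)/2}\le A_0(R/V)^s\le A .
\]

\emph{Step 3: the coefficient.} Let $\varphi(x)=\chi(Kx)(1+\cos K_1x_1)$. If
$\eta\ge1$, put
\[
a=A\psi(v)\varphi(x),\qquad\psi=R^{3-\eta}\chi(Rv-4e_2).
\]
If $\eta<1$, put $t_j=j/(20K)$ and
\[
a=A\psi(v)\sum_{0\le j\le R}\varphi(x+t_jv),\qquad
\psi=N\chi(10Nv_1,\,v_2-4,\,v_3).
\]
In the sum, the supports have bounded overlap. In both cases $\|\psi\|_E\lesssim1$,
a derivative of $a$ in $x$ costs $O(K_1)$, and a derivative in $v$ costs $O(NR)$. The
$L^2$ size of $a$ is $O(AK^{-3/2}R^\kappa N^{1/2})$. Therefore
\[
\|a\|_{X^{r,\alpha r}_\ell}\lesssim N^{-1/2},\qquad
\|S(t)a\|_{E,j}\lesssim A\quad(t\le T),
\]
and the last bound holds even with $NR$ in place of $V$. For $|v|\le2/R$, the distance
from $v$ to the support of $\psi$ is at least $1/R$, and
\begin{equation}\label{psipot}
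\psi*|z|^{-\eta}\sim1,\qquad\psi*|z|^\gamma\lesssim R^{2s}.
\end{equation}
We claim that
\begin{equation}\label{abar}
\bar a(v):=\int_0^T\!\!\int\chi^2(Kx)\cos(K_1x_1)\,S(t)a\,dxdt\sim TK^{-3}A\psi(v).
\end{equation}
Indeed, $\int\chi^2(Kx)\cos(K_1x_1)\varphi(x-x')dx$ vanishes if $K|x'|\ge2$, and
otherwise it equals
\[
K^{-3}\Big(\frac12\cos(K_1x'_1)\int\chi^2(X)\chi(X-Kx')dX+O(N^{-1})\Big).
\]
If $\eta\ge1$, then $x'=tv$ and $K_1|x'|\le5/N$ by \eqref{par}. If $\eta<1$, then
$x'=(t-t_j)v$ with $3\le|v|\le6$. Only $O(1)$ indices $j$ contribute, and for each of
them $K_1|x'_1|\le1/15$. For one of them $K|x'|\le3/10$. This proves \eqref{abar}.

\emph{Step 4: the first iterate.} Let $F$ and $\tilde F$ be classical solutions on
$[0,T]$ with the data $\mu+a+u$ and $\mu+a$. Both data satisfy \eqref{small}. Write
$a_t=S(t)a$ and $u_t=S(t)u$. We use \eqref{picard}, \eqref{res} and Lemma
\ref{l-stab}, with $J$ so large that the right side of \eqref{res} is
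$O(q^2\|u\|_{L^1})$. Up to an error of this size in $L^1$,
\begin{multline*}
(F-\tilde F)(T)=u_T+\int_0^TS(T-t)\big\{Q(a_t,u_t)+Q(u_t,a_t)\\
+Q(\mu+u_t,u_t)+Q(u_t,\mu)\big\}dt .
\end{multline*}
Take the scalar product with the bounded function $h=\chi(Kx)\cos(K_1x_1)\Xi(v)$.
\begin{itemize}
\item Repeated integration by parts in $x_1$ gives $(u_T,h)=O(N^{-j}\|u\|_{L^1})$ for
every $j$.
\item By \eqref{par}, $\|S(t-T)h-h\|_{L^\infty}\lesssim1/N$ and
$\|u_t-u\|_{L^1,5}\lesssim\|u\|_{L^1}/N$. So we may drop $S(T-t)$, and replace
$Q(a_t,u_t)$ by $Q(a_t,u)$, at the cost $O(qN^{-1}\|u\|_{L^1})$.
\item A derivative of $u_t$ in $x$ costs only $K$. After one integration by parts in
$x_1$, the last two terms contribute $O(qN^{-1}\|u\|_{L^1})$.
\item By \eqref{b2} with $NR$ in place of $V$, the term $Q(u_t,a_t)$ contributes
$O(qN^{-2s}\|u\|_{L^1})$.
\end{itemize}
It follows that
\[
((F-\tilde F)(T),h)=U\,(Q(\bar a,\Xi),\Xi)_{L^2_v}+o(N^{-r/2}\|u\|_{L^1}).
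\]
By \eqref{canc},
\[
-2(Q(\bar a,\Xi),\Xi)=\iiint B\,\bar a_*(\Xi'-\Xi)^2
-C_b\int(\bar a*|z|^\gamma)\Xi^2 .
\]
If $v$ is within $1/(2V)$ of the centre of a bump and $2/V\le|y|\le3/V$, then
$\Xi=1$ and $\Xi'=0$. The integral of $B$ over these $\sigma$ is at least
$cV^{2s}|z|^{-\eta}$. By \eqref{psipot} and \eqref{abar}, the right side is at least
$TK^{-3}A(cV^{2s}-CR^{2s})\|\Xi\|^2$. Hence
\[
|((F-\tilde F)(T),h)|\gtrsim N^{-r/2}\|u\|_{L^1}\sim N^{-r/2}\|u\|K^{-3/2}\|\Xi\| .
\]
On the other hand, $\|h\|_{H^{-r}_xL^2_v}\lesssim K_1^{-r}K^{-3/2}\|\Xi\|$, because
$\hat\chi$ decays rapidly and $K$ is a power of $N$. We conclude that
\[
\|(F-\tilde F)(T)\|_{H^r_xL^2_v}\gtrsim N^{-r/2}K_1^r\|u\|=N^{r/4}.
\]
The data $(a+u)/M$ and $a/M$ are non-negative, are supported in $|v|\le6$, and tend to
$0$ in $X^{r,\alpha r}_\ell$. For large $V$, at least one of them has the property
stated in the theorem. \qed

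\subsection{Proof of Theorem \ref{th-vac}}
Fix a small $\rho>0$, and take
\[
F_0=\big(1-\chi(x/\rho)\big)\mu+u,\qquad
u=K^{-r}\chi(4x/\rho)(1+\cos Kx_1)\chi(v).
\]
For $K\ge1/\rho$, we have $\|g_0\|_{X^{r,\alpha r}_\ell}\lesssim\rho^{3/2-r}$. From
now on the constants may depend on $\rho$, and $K\to\infty$. Let $K_1=K$,
$V=K^{1/\alpha+\epsilon}$ and $T=V/K$, with a small $\epsilon>0$. Since $\alpha>1$,
$T$ is a negative power of $K$.

The datum $u$ alone satisfies \eqref{small} with $F_\infty=0$ and $A=K^{-r}$. Indeed,
$r>r_c\ge1+s/\alpha$ gives $(1+2s)/\alpha-1-r<0$, so that $q$ is bounded by a negative
power of $K$. Let $u^a$ be the partial sum of order $J$ of its Picard series. It is
supported in $|x|\le\rho/4+C_JT$.

Let $F^b$ be the Taylor polynomial in $t$, of degree $J$, of the formal solution with
datum $(1-\chi(x/\rho))\mu$. It does not depend on $K$, and it solves \eqref{eqF} up to
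$O(t^J)$ in $L^1$. It vanishes for $|x|<\rho/2$, since the equation is local in $x$.
Thus $Q(F^b,u^a)=Q(u^a,F^b)=0$, and Lemma \ref{l-stab} applies to $F^b+u^a$. For
large $J$, every classical solution on $[0,T]$ therefore satisfies
\[
\|F(T)-F^b(T)-S(T)u\|_{L^1}=o(K^{-r}).
\]
Let $h=\chi(4x/\rho)\chi(v)\cos(Kx_1-Vv_1)$. Then $(F^b,h)=0$,
$(S(T)u,h)\gtrsim K^{-r}$ and $(\mu,h)=o(K^{-r})$. Hence
$(g(T),Mh)\gtrsim K^{-r}$. Since
$\|Mh\|_{L^2_xH^{-\alpha r}_v}\lesssim V^{-\alpha r}$, we get
\[
\|g(T)\|_{L^2_xH^{\alpha r}_v}\gtrsim K^{\epsilon\alpha r}\to\infty .
\]
This proves the theorem. \qed

\end{document}
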